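# Sums of squares beyond the Hurwitz–Radon bound over the reals and the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many squares of bilinear forms are needed to write $(x_1^2+\dots+x_n^2)(y_1^2+\dots+y_n^2)$? Over $\mathbb R$ and $\mathbb Z$, the best known upper bound has been $O(n^2/\log n)$, which follows from the Hurwitz–Radon theorem of 1922–23. We show that this order is not optimal over either ring. Over $\mathbb R$ we replace the saving $\log n$ by $\exp((\log n)^{1/3-o(1)})$. Over $\mathbb Z$ we replace it by $(\log n)^{\Omega(\log\log n)}$. The same construction gives classical channels whose zero-error capacity increases exponentially when entanglement is available.

## 1. Introduction

A *formula of size $[r,N,s]$* over a commutative ring $R$ is an identity
$$(x_1^2+\dots+x_r^2)(y_1^2+\dots+y_N^2)=z_1^2+\dots+z_s^2$$
in which each $z_i$ is a bilinear form in $x,y$ with coefficients in $R$. Let $\sigma_R(n)$ be the least $s$ for which a formula of size $[n,n,s]$ exists. Finding the growth of $\sigma_R(n)$ is the asymptotic form of Hurwitz's problem of 1898; see [Sh]. All logarithms below are to base 2.

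### Previous results

Hurwitz and Radon determined the formulas of size $[r,N,N]$, which correspond to Clifford modules. For $N$ a power of two, the largest $r$ is $2\log N+O(1)$, and integer coefficients suffice [Sh]. Adding such identities gives
$$\sigma_{\mathbb R}(n)\le\sigma_{\mathbb Z}(n)=O(n^2/\log n).\tag{1}$$

A conjecture in [H1] would have implied that this order is optimal. Hrubeš [H2] later proved the bound $O(n^{1.62})$ over $\mathbb C$ and over fields of positive characteristic. His construction does not apply over $\mathbb R$. Complex formulas need not have real counterparts: Zhang and Zhu [ZZ] showed that $[12,12,18]$ occurs over $\mathbb C$ but not over $\mathbb R$. To my knowledge, (1) has remained the best upper bound over $\mathbb R$ and $\mathbb Z$, and whether it is optimal there has been open.

For lower bounds, Hrubeš, Wigderson and Yehudayoff [HWY2] proved $\sigma_{\mathbb Z}(n)=\Omega(n^{6/5})$. As reported in [E], Liu and Sra recently obtained a sum-of-squares lower bound strong enough for the application to non-commutative circuits in [HWY1]. This paper concerns upper bounds only.

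### New results

**Theorem A.** For every $n\ge4$,
$$\sigma_{\mathbb R}(n)\le 8n^2\cdot 2^{-(\log n)^{1/3}/(7(\log\log n)^2)}.$$

**Theorem B.** For every $n\ge16$,
$$\sigma_{\mathbb Z}(n)\le 4n^2\cdot2^{-k^2},\qquad k=\left\lfloor\frac{\log\log n-2}{3}\right\rfloor .$$
In particular, $\sigma_R(n)=o(n^2/(\log n)^C)$ for every constant $C$ and every commutative ring $R$.

Thus the Hurwitz–Radon order is not optimal over $\mathbb R$ or $\mathbb Z$, even up to powers of the logarithm. I do not obtain $O(n^{2-\varepsilon})$ over these rings, and that question remains open.

The construction also applies to zero-error communication. Entanglement can increase the zero-error capacity of a classical channel [LMMOR, BBG]. In those examples the capacity, measured in bits, increases by a bounded factor. We obtain an exponential increase.

**Theorem C.** For every power of two $m$, there is a classical channel with zero-error capacity at most $\log(2m^2+1)$ bits per use, over which $m$ bits can be sent without error in one use with finite-dimensional entanglement.

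### Method

The starting point is the method of Furutani and Markina [FM] for finding integral bases of Clifford modules. They decompose a module into joint eigenspaces of commuting involutions that are products of Clifford generators. Orthogonality then comes from differing eigenvalues or from skew-symmetry. Integrality comes from an action by signed permutations.

We use the same mechanisms, but choose a *different* commuting family for each block of variables. Whenever eigenspaces belonging to two blocks fail to be orthogonal, a skew-symmetric Clifford product kills the cross term.

Three other ideas are borrowed.

- Tensoring Clifford products with vectors that have prescribed orthogonality is due to Hrubeš [H2].
- The sign relation (6) below is of the kind found in the Mermin–Peres configurations [M].
- Section 5 combines the OR reduction of Høyer and Špalek [HS] with angle doubling from instantaneous nonlocal measurement [CCJP].

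## 2. Labelled decompositions give formulas

Let $E_\ell=\mathbb F_2^\ell\times\mathbb F_2^\ell$. For $a=(\xi,\lambda)$ and $b=(\eta,\kappa)$ in $E_\ell$, put
$$\beta(a,b)=\lambda\cdot\eta,\qquad q(a)=\beta(a,a),\qquad \omega(a,b)=\beta(a,b)+\beta(b,a).$$
Write $\bar a=(\lambda,\xi)$, so that $\omega(a,b)=\bar a\cdot b$. Call $a$ *singular* if $q(a)=0$. For singular $a,b$ we have $q(a+b)=\omega(a,b)$.

Define signed permutation matrices of order $2^\ell$ by
$$W(\xi,\lambda)e_h=(-1)^{\lambda\cdot h}e_{h+\xi}\qquad(h\in\mathbb F_2^\ell).$$
Up to sign, these are the products of generators of the Clifford algebra $\mathrm{Cl}_{\ell,\ell}$. Directly from the definition,
$$W(a)W(b)=(-1)^{\beta(a,b)}W(a+b),\qquad W(a)^{T}=(-1)^{q(a)}W(a).\tag{2}$$

**Definition.** A *system* of *length* $\ell$ and *size* $Q$ on a finite set $X$ assigns to each $x\in X$ a family of Hermitian projections $\Pi_x(a)$ on $\mathbb C^{2^Q}$. They are indexed by the singular $a\in E_\ell$, are mutually orthogonal, and sum to the identity. Zero projections are allowed, and we put $\Pi_x(a)=0$ for nonsingular $a$.

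- The system has *value* $c\in\mathbb F_2$ on the pair $x,y$ if $\omega(a,b)=c$ whenever $\Pi_x(a)\Pi_y(b)\ne0$. A pair need not have a value.
- It is *complete* if it has value $1$ on every pair of distinct points.
- It is *integral* if the matrices
$$\sum_\lambda(-1)^{\lambda\cdot h}\,\Pi_x(\xi,\lambda)\tag{3}$$
have integer entries for all $x,\xi,h$.

To specify a system, it suffices to give each $x$ an orthogonal decomposition of $\mathbb C^{2^Q}$ with a singular label on each piece. Pieces with equal labels are then added. Values can be checked on the original pieces.

A system of size $0$ just assigns one label to each point, and it is integral.

**Lemma 1.** Suppose there is a complete system of length $\ell$ and size $Q$ on $t$ points, and that
$$\log n\ge\max\{\ell,\ Q+\log t+1\}.$$
Then $\sigma_{\mathbb R}(n)\le4n^2/t$. If the system is integral, then $\sigma_{\mathbb Z}(n)\le4n^2/t$.

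*Proof.* Put $d=2^Q$, $N=2^\ell$ and $T_x=\sum_a\Pi_x(a)\otimes W(a)$. For $v=(v_x)\in(\mathbb C^d)^X$ and $w\in\mathbb R^N$, define
$$B(v,w)=\sum_xT_x(v_x\otimes w).$$
Then
$$\|B(v,w)\|^2=\sum_{x,y,a,b}\langle\Pi_x(a)v_x,\Pi_y(b)v_y\rangle\,\langle W(a)w,W(b)w\rangle .$$
The terms with $x=y$ add up to $\|v\|^2\|w\|^2$.

Suppose $x\ne y$ and the first factor is nonzero. Completeness gives $q(a+b)=1$. By (2), the real matrix $W(a)^TW(b)=\pm W(a+b)$ is skew-symmetric. Since $w$ is real, the second factor vanishes.

Hence $\|B(v,w)\|^2=\|v\|^2\|w\|^2$. Identifying $\mathbb C$ with $\mathbb R^2$ gives a real formula of size $[2td,N,2dN]$.

The blocks of $T_x$ are the matrices (3). So if the system is integral, restricting to real $v$ gives an integer formula of size $[td,N,dN]$.

In both cases we have a formula $[r,N,s]$ with $r,N\le n$ and $s=rN/t$. Split the two sets of $n$ variables into groups of sizes $r$ and $N$, padding with zeros. Applying the formula to every pair of groups uses
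$$\lceil n/r\rceil\lceil n/N\rceil s\le4n^2/t$$
squares. ∎

## 3. Joining two systems

The next lemma is the main step. It forms the logical OR of two values, at a cost in length that is only linear.

**Lemma 2.** Let $S,S'$ be systems on $X$, with lengths $\ell,\ell'$ and sizes $Q,Q'$. There is a system $S\vee S'$ of length $2\ell+2\ell'$ and size $Q+Q'+2\ell\ell'+1$ with the following properties.

1. It has value $1$ on every pair on which $S$ or $S'$ has value $1$.
2. It has value $0$ on every pair on which both have value $0$.
3. It is integral if $S$ is integral and $Q'=0$.

*Proof.* **Step 1: commuting involutions.** Let $u=(a,a')$ and $v=(b,b')$ lie in $E_\ell\times E_{\ell'}$, with $a=(\xi,\lambda)$ and $b=(\eta,\kappa)$. Regard $a',b'$ as vectors in $\mathbb F_2^{2\ell'}$. Define $g(u,v)\in E_{2\ell\ell'+1}$ by
$$g(u,v)=\Big(\big(\xi\otimes b'+\eta\otimes a',\ \omega(a',b')\big),\ \big(\lambda\otimes\overline{b'}+\kappa\otimes\overline{a'},\ \omega(a,b)\big)\Big).$$
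This map is bilinear and symmetric, and $g(u,u)=0$. Put
$$\varepsilon_u(v)=\beta(a,b)\,\omega(a',b'),\qquad Z_u(v)=(-1)^{\varepsilon_u(v)}\,W(g(u,v)).$$

Assume $a$ is singular. For $w=(c,c')$, expanding the dot product gives
$$\begin{aligned}
\beta\big(g(u,v),g(u,w)\big)
&=q(a)\omega(b',c')+\beta(a,c)\omega(b',a')+\beta(b,a)\omega(a',c')\\
&\qquad+\beta(b,c)\omega(a',a')+\omega(a,b)\omega(a',c')\\
&=\beta(a,c)\omega(a',b')+\beta(a,b)\omega(a',c')\\
&=\varepsilon_u(v+w)+\varepsilon_u(v)+\varepsilon_u(w).
\end{aligned}$$
By (2), it follows that
$$Z_u(v)Z_u(w)=Z_u(v+w).\tag{4}$$
So for fixed $u$ the matrices $Z_u(v)$ are commuting orthogonal involutions. In particular they are symmetric. The definitions also give
$$Z_u(u)=I,\tag{5}$$
$$Z_u(v)=(-1)^{\omega(a,b)\,\omega(a',b')}\,Z_v(u).\tag{6}$$

**Step 2: joint eigenspaces.** From now on $a,a',b,b'$ are singular whenever $u$ and $v$ are used to index families. For $\mu=(\mu_1,\mu_2,\mu_3)\in\mathbb F_2^\ell\times\mathbb F_2^\ell\times\mathbb F_2^{2\ell'}$, write
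$$\mu\cdot v=\mu_1\cdot\eta+\mu_2\cdot\kappa+\mu_3\cdot b'.$$
Let $R_u(\mu)$ be the projection onto the subspace where $Z_u(w)=(-1)^{\mu\cdot w}$ for all $w\in E_\ell\times E_{\ell'}$. By (4), these subspaces form an orthogonal decomposition. By (5),
$$R_u(\mu)\neq0\ \Longrightarrow\ \mu\cdot u=0.\tag{7}$$
Multiply (6) by $R_u(\mu)$ on the left and $R_v(\nu)$ on the right. This gives
$$R_u(\mu)R_v(\nu)\ne0\ \Longrightarrow\ \mu\cdot v+\nu\cdot u=\omega(a,b)\,\omega(a',b').\tag{8}$$

**Step 3: the new system.** Give $x$ the decomposition formed by the nonzero projections
$$\Pi_x(a)\otimes\Pi'_x(a')\otimes R_u(\mu),\qquad u=(a,a').$$
Write $a'=(\xi',\lambda')$, and label this piece by
$$L(u,\mu)=\Big((\xi,\ \mu_2,\ a'),\ \big(\mu_1+\lambda,\ \lambda,\ \mu_3+(\lambda',0)\big)\Big)\in E_{2\ell+2\ell'}.$$
We compute
$$\beta\big(L(u,\mu),L(v,\nu)\big)=\beta(a,b)+\beta(a',b')+\mu_1\cdot\eta+\nu_2\cdot\lambda+\mu_3\cdot b'.$$
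In particular $q(L(u,\mu))=q(a)+q(a')+\mu\cdot u$, which is $0$ by (7). So the labels are singular. Symmetrizing gives
$$\omega\big(L(u,\mu),L(v,\nu)\big)=\omega(a,b)+\omega(a',b')+\mu\cdot v+\nu\cdot u.$$

Suppose a piece for $x$ and a piece for $y$ have nonzero product. Then the product is nonzero in each of the three tensor factors. By (8), the pairing of their labels is
$$\omega(a,b)+\omega(a',b')+\omega(a,b)\,\omega(a',b').$$
This is the OR of $\omega(a,b)$ and $\omega(a',b')$, which proves properties 1 and 2.

**Step 4: integrality.** Suppose $S$ is integral and $Q'=0$. Fix $x$, which determines $a'$. Fix the first half $(\xi,\mu_2,a')$ of a label, and fix $h=(h_1,h_2,h_3)$. Put $v_h=((h_1,0),h_3)$.

After summing over $\mu_1$ and $\mu_3$, the matrix (3) for the new system becomes
$$\pm\sum_\lambda(-1)^{\lambda\cdot(h_1+h_2)}\,\Pi_x(\xi,\lambda)\otimes Z_u(v_h)D,\qquad D=\sum_{\mu_1,\mu_3}R_u(\mu),\tag{9}$$
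where $u=((\xi,\lambda),a')$ and $\lambda$ runs over the vectors with $\lambda\cdot\xi=0$.

The matrix $D$ is the joint eigenprojection, for the character $\mu_2$, of the matrices
$$Z_u\big((0,\kappa),0\big)=W\big(0,\ (\kappa\otimes\overline{a'},\ \kappa\cdot\xi)\big),\qquad\kappa\in\mathbb F_2^\ell .$$
These are diagonal and do not depend on $\lambda$. So $D$ is a diagonal $0/1$ matrix independent of $\lambda$.

The first half of $g(u,v_h)$ is independent of $\lambda$. Its second half and $\varepsilon_u(v_h)$ are linear in $\lambda$. Hence each entry of $Z_u(v_h)D$, as a function of $\lambda$, is either identically zero or of the form $(-1)^{\lambda\cdot h'}$.

Every block of (9) is therefore zero or, up to sign, a matrix (3) of $S$. This proves property 3. ∎

**Corollary 3.** Let $J$ be a power of two and $\ell_0\ge1$. Take $J$ systems on $X$, each of length at most $\ell_0$ and size at most $\ell_0^2$. They have a join of length at most $J^2\ell_0$ and size at most $J^4\ell_0^2$. It has value $1$ wherever one of them does, and value $0$ wherever all of them do.

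*Proof.* Apply Lemma 2 along a balanced binary tree. At each level, bounds $(\ell,\ell^2)$ on length and size become $(4\ell,\,4\ell^2+1)$, and $4\ell^2+1\le(4\ell)^2$. ∎

## 4. Integer formulas: proof of Theorem B

The case $k=0$ is trivial, so assume $k\ge1$. Put $L=2^k$. The labels
$$a_p=(e_p,\ e_1+\dots+e_{p-1})\in E_L\qquad(1\le p\le L)$$
are singular, and $\omega(a_p,a_{p'})=1$ for $p\neq p'$.

On $X=\{1,\dots,L\}^k$, let $S_i$ be the system of size $0$ that labels $x$ by $a_{x_i}$. It has value $1$ whenever $x_i\ne y_i$. By Lemma 2, the system
$$(\cdots((S_1\vee S_2)\vee S_3)\cdots)\vee S_k$$
is complete and integral.

The successive lengths satisfy $\ell_1=L$ and $\ell_{i+1}=2\ell_i+2L$. Thus $\ell_i=(3\cdot2^{i-1}-2)L$, and the final length is at most $2\cdot4^k$. The final size is
$$Q=\sum_{i=1}^{k-1}(2\ell_iL+1)\le\sum_{i=1}^{k-1}3\cdot2^iL^2\le3\cdot8^k .$$

There are $t=2^{k^2}$ points. The choice of $k$ gives
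$$\log n\ge4\cdot8^k\ge\max\{\ell_k,\ Q+k^2+1\}.$$
Lemma 1 now gives $\sigma_{\mathbb Z}(n)\le4n^22^{-k^2}$. An integer identity holds over every commutative ring. ∎

## 5. Real formulas: proof of Theorem A

Corollary 3 alone would give a saving of $2^{\Omega((\log n)^{1/4})}$. To improve the exponent, we first build systems that test Hamming distances modulo powers of two. Far fewer joins are then needed.

For $x,y\in\{0,1\}^m$ and $1\le k\le m$, let
$$\Delta_k(x,y)=\#\{l<k:\ x_l\ne y_l\}.$$

**Lemma 4.** For $1\le k\le m$ and $j\ge0$, there is a system $D_{k,j}$ on $\{0,1\}^m$, of length and size at most $(k-1)(j+1)+2$, with the following property. If $x_k\ne y_k$ and $\Delta_k(x,y)=c\,2^j$ for an integer $c$, then $D_{k,j}$ has value $c\bmod2$ on $x,y$.

*Proof.* Put $\zeta=\exp(\pi\sqrt{-1}/2^j)$ and
$$P=\{*\}\cup\{(l,i):1\le l<k,\ 0\le i\le j\}.$$
We work in $(\mathbb C^2)^{\otimes P}$, with basis $e_s$ indexed by $s\in\{\pm1\}^P$. For $F\subseteq P$, let $s^F$ be $s$ with the coordinates in $F$ negated. Labels will lie in $E_{|P|+1}$.

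**Points $y$ with $y_k=1$.** Define
$$Y_*e_s=e_{s^{\{*\}}},\qquad Y_{l,i}\,e_s=\zeta^{\,2^iy_ls_{l,i}}\,e_{s^{\{(l,i)\}}}.$$
These are unitary involutions on distinct tensor factors, so they are Hermitian and commute. Label the joint eigenspace with eigenvalues $((-1)^{\kappa_p})_{p\in P}$ by $(0,(\kappa,1))$.

**Points $x$ with $x_k=0$.** Put $\rho_l=1-2x_l$ and $w=\sum_{l<k}x_l$. Let $\tau_l(s)$ be the least $i$ with $s_{l,i}=\rho_ls_*$. If there is none, put $\tau_l(s)=j$. Then
$$\sum_{i\le\tau_l(s)}2^is_{l,i}\equiv\rho_ls_*\pmod{2^{j+1}}.\tag{10}$$
Indeed, in the first case the sum is $\rho_ls_*(2^{\tau_l}-(2^{\tau_l}-1))$. In the second it is $-\rho_ls_*(2^{j+1}-1)$.

Let
$$F(s)=\{*\}\cup\{(l,i):i\le\tau_l(s)\}.$$
Negating the coordinates in $F(s)$ preserves the products $s_*s_{l,i}$ for $i\le\tau_l(s)$. It therefore preserves every $\tau_l$, and hence $F(s)$. Consequently
$$Ge_s=\zeta^{-ws_*}\,e_{s^{F(s)}}$$
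defines a unitary involution that preserves each space $H_F=\operatorname{span}\{e_s:F(s)=F\}$. Label the $(-1)^\gamma$-eigenspace of $G$ in $H_F$ by $((\mathbf 1_F,\gamma),0)$.

All the labels have one half equal to zero, so they are singular.

**The value.** By symmetry, assume $x_k=0$ and $y_k=1$. We have
$$\Delta_k(x,y)=w+\sum_{l<k}\rho_ly_l.$$
Put $Y_F=\prod_{p\in F}Y_p$. For $e_s\in H_F$, equation (10) gives
$$Y_Fe_s=\zeta^{\,s_*\sum_{l<k}\rho_ly_l}\,e_{s^F}=\zeta^{\,s_*\Delta_k(x,y)}\,Ge_s=(-1)^c\,Ge_s .$$

So the Hermitian operator $Y_F$ acts as $(-1)^{c+\gamma}$ on the piece $(F,\gamma)$ of $x$. It acts as $(-1)^{\mathbf 1_F\cdot\kappa}$ on the piece $\kappa$ of $y$. If these pieces are not orthogonal, the eigenvalues agree, so
$$\mathbf 1_F\cdot\kappa+\gamma\equiv c\pmod 2.$$
The left side is the pairing $\omega$ of the two labels. ∎

**Proposition 5.** Let $m\ge2$, and let $J$ be the least power of two with $J\ge\log m$. There is a complete system on $\{0,1\}^m$ of length at most $5m^2J^3$ and size at most $4m^3J^6$.

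*Proof.* Fix $k$. Join $D_{k,0},\dots,D_{k,J-1}$ by Corollary 3, with $\ell_0=2mJ$. The result $C_k$ has length at most $2mJ^3$ and size at most $4m^2J^6$.

Consider a pair with $x_k\ne y_k$.

- If $\Delta_k(x,y)=0$, every $D_{k,j}$ has value $0$, so $C_k$ has value $0$.
- Otherwise $0<\Delta_k(x,y)<m$, so $\Delta_k(x,y)$ is an odd multiple of $2^j$ for some $j<J$. Then $C_k$ has value $1$.

Now change the labels of $C_k$. At points with $x_k=0$, replace $a$ by $((a,1),0)$. At points with $y_k=1$, replace $b$ by $(0,(\bar b,1))$. The new labels are singular, and the new length is at most $4mJ^3+1$.

Two new labels of the same kind pair to $0$. Two of different kinds pair to $\omega(a,b)+1$. So the new system has value $1$ on $x,y$ if $k$ is the first position where they differ, and value $0$ otherwise.

Finally, take the tensor product of these $m$ systems and concatenate their labels. Lengths, sizes and values add. Distinct points have exactly one first differing position, so the product is complete. ∎

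*Proof of Theorem A.* Put
$$m=\left\lfloor\frac{(\log n)^{1/3}}{7(\log\log n)^2}\right\rfloor .$$
It suffices to prove $\sigma_{\mathbb R}(n)\le4n^2/2^m$, which is trivial for $m<2$.

For $m\ge2$, take the system of Proposition 5. Since $J\le2\log m\le2\log\log n$, its parameters satisfy
$$\max\{\ell,\ Q+m+1\}\le5m^3J^6\le320\,m^3(\log\log n)^6\le\log n .$$
Apply Lemma 1 with $t=2^m$. ∎

## 6. Zero-error communication: proof of Theorem C

On $X=\{0,1\}^m$, consider the $m$ systems of length $1$ and size $0$ that label $x$ by $(1+x_i,\,x_i)$. Corollary 3 joins them into a complete system of length $\ell\le m^2$.

Define a channel with input set $E_\ell$. On input $a$, it chooses $b$ uniformly subject to $\omega(a,b)=0$ and outputs the unordered set $\{a,b\}$. Two inputs can be confused exactly when $\omega$ vanishes on them. Channels with such symplectic confusability graphs were studied in [LMMOR].

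**Without entanglement.** We use Haemers' rank argument [Ha]. The matrix $(1+\omega(a,b))_{a,b}$ has rank at most $2\ell+1$ over $\mathbb F_2$. Its $r$-th tensor power, restricted to a zero-error code of block length $r$, is an identity matrix. Such a code therefore has at most $(2\ell+1)^r$ words. The capacity is at most $\log(2m^2+1)$.

**With entanglement.** We use the protocol of [CLMW]. The parties share a maximally entangled state on $\mathbb C^{2^Q}\otimes\mathbb C^{2^Q}$. To send $x$, the sender measures with the complex conjugates of the projections $\Pi_x(a)$ and transmits the outcome $a$. The receiver's state is then supported on the range of $\Pi_x(a)$.

Suppose the output is $\{a,b\}$. The form $\omega$ vanishes on every pair from this set. By completeness, the subspaces
$$\operatorname{ran}\Pi_y(a)+\operatorname{ran}\Pi_y(b)\qquad(y\in X)$$
are mutually orthogonal. The receiver's state lies in the one indexed by $x$, so a measurement recovers $x$ with certainty. ∎
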